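\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\def\Hom{{\mathrm{Hom}}}
\def\Rep{{\mathrm{Rep}}}
\def\Aut{{\mathrm{Aut}}}
\def\Sym{{\mathrm{Sym}}}
\def\wt{{\mathrm{wt}}\,}
\def\M{{\mathbb M}}
\def\C{{\mathbb C}}
\def\1{{\mathbf 1}}

\title{\huge Standard constructions and mirror extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that tensor products, cosets, fixed points and simple current extensions, applied to lattice and affine vertex operator algebras, do not produce all unitary strongly rational vertex operator algebras. We also prove that they do produce the classical proposed counterexamples: the exceptional theory of Kawahigashi and Longo with central charge $144/145$, and Xu's mirror extensions.\par
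2020MSC: 17B69, 81T40, 81R15.
\end{abstract}

\section{Introduction}
Most known chiral rational conformal field theories are built from lattices and loop groups by four constructions: tensor product, coset, orbifold (fixed points under a finite group) and simple current extension. We call such theories standard (cf. Definition \ref{standard}). The expectation that there are no others goes back to Moore and Seiberg \cite{MS}. It is recorded and questioned in \cite{X1} and \cite{K1}, and in a more open-ended form in \cite{EG1}.

Several counterexamples have been proposed. One is the exceptional net with $c=144/145$ of \cite{KL}, which is described in \cite{K2} as apparently unrelated to other constructions. Xu \cite{X1} recognized it as a mirror extension and proposed infinitely many more. Recent candidates are the Haagerup vertex operator algebras (VOAs) and their relatives (cf. \cite{Hu}, \cite{Ri}, \cite{WHL}). As far as we know none of these has been proved to be non-standard. The difficulty is that a chain of constructions can be arbitrarily long, can pass through arbitrarily large central charge, and can use embeddings and automorphisms which are invisible in its ingredients.

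In this paper we answer the question for unitary VOAs. Our first result is that the level-rank and diagonal mirror extensions of \cite{X1} are all standard, and that the $c=144/145$ theory needs only tensor products and cosets (cf. Th. \ref{main1}). The proof lowers the central charge by changing the ambient lattice, and then completes the mirror extension to a holomorphic theory. The latter technique is from \cite{X2}, whose results together with \cite{ELMS} already cover $SU(2)_{10}$ and $SU(3)_9$. Our second result is that non-standard holomorphic VOAs nevertheless exist. They still exist if one allows all unitary subalgebras, and adds all unitary VOAs below any given central charge as ingredients (cf. Th. \ref{main2}).

The examples in Th. \ref{main2} are obtained by adjoining the twisted sectors of a perfect group (cf. \cite{EG2}, \cite{GK} for this operation). Thus the theorem concerns the four constructions as listed above. It does not decide the broader question in which this operation is also counted as an orbifold, nor the question for modular tensor categories.

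In \S2 we collect known results, \S3 treats the mirror extensions, and \S4 contains the non-standard examples and two questions.

\section{Preliminaries}
\subsection{Unitary vertex operator algebras}\label{unitary}
All VOAs are simple and unitary, subalgebras are unitary subalgebras, and finite groups act unitarily. The following facts are in \S5 of \cite{CKLW}. The unitary structure of a VOA is unique up to automorphism. A subalgebra $U\subset Y$ has its own conformal vector $e$, and $L_0^e$ and $L_0-L_0^e$ are commuting nonnegative operators on $Y$. The coset and the double coset are the subalgebras
$$U^c=\ker L_0^e,\qquad U^{cc}=\ker (L_0-L_0^e).$$
We call $U$ {\it normal} if $U=U^{cc}$.

We write $V_L$ for the VOA of a positive definite even lattice, and $G_k$ for the affine VOA at positive integer level $k$. Strongly rational means rational and $C_2$-cofinite. For such a VOA $U$ every weak module is a direct sum of irreducible ones \cite{ABD}, and $\Rep(U)$ is a modular tensor category, whose global dimension we denote by $\mu_U$. We call $U$ holomorphic if it is strongly rational and $\mu_U=1$.

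\subsection{Extensions and orbifolds}
An {\it extension} of $U$ is a simple VOA of CFT type which contains $U$ and has the same conformal vector.

\begin{theorem}\label{known}
Let $U$ and $U'$ be strongly rational.\par
(1) The irreducible $U$-modules are unitary, so those other than $U$ have positive conformal weight. Extensions $Y$ of $U$ correspond to connected \'etale algebras in $\Rep(U)$. They are strongly rational, and the unitary structure of $U$ extends to them. $\Rep(Y)$ is the category of local modules, and $\mu_U=\mu_Y[Y:U]^2$, where $[Y:U]$ is the dimension of the algebra.\par
(2) $U^A$ is strongly rational for every finite group $A\subset\Aut(U)$.\par
(3) $U$ and $U'$ are cosets of each other in some holomorphic VOA if and only if there is a braid-reversing equivalence $\Rep(U)\simeq\Rep(U')$.\par
(4) If the Witt class of $\Rep(U)$ is trivial, then $U$ has a holomorphic extension.
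\end{theorem}
Part (1) combines the complete unitarity theorem of the recent preprint \cite{OA} with \cite{HKL} and \cite{CGGH}. Part (2) is in \cite{CM} for solvable $A$, which suffices for \S3; for general $A$ see \cite{Mi}, \cite{Mc}, and Th. 2.62 of \cite{FT}. For (3) see \cite{CKM} and \S4 of \cite{DNR}. Part (4) follows from (1) and \cite{DMNO} (also cf. \cite{MR}).

If $A$ is finite abelian, $Y$ is called a {\it simple current extension} of $Y^A$. The eigenspaces of $A$ are inequivalent $Y^A$-modules, so $A$ is automatically unitary for the structure provided by (1).

\begin{definition}\label{standard}
The class of standard VOAs is the smallest class closed under isomorphism which contains all $V_L$ and $G_k$, and which is closed under tensor products, cosets by standard subalgebras, fixed points under finite groups, and simple current extensions.
\end{definition}

\begin{theorem}\label{small}
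A holomorphic VOA with $c=16$ is a lattice VOA \cite{DM}. A holomorphic VOA with $c=24$ and nonzero weight one space is a simple current extension of $V_\Lambda^{\langle g\rangle}$, where $\Lambda$ is the Leech lattice and $g$ has finite order \cite{ELMS}. In particular these VOAs are standard.
\end{theorem}

\subsection{Mirror extensions}\label{mirror}
Mirror extensions were introduced for nets in \cite{X1}; for VOAs see \cite{Lin} and \cite{CKM}. We use a description which makes their functoriality visible.

Let $U\subset Y$ be normal, with $U$ and $U^c$ strongly rational, and fix an extension $E$ of $U$. Then $Y=\bigoplus_\lambda\lambda\otimes Y_\lambda$ is a commutative algebra in $\Rep(U)\boxtimes\Rep(U^c)$. The commutative Frobenius algebra $E$ is also a cocommutative coalgebra in $\Rep(U)$, so convolution makes
$$\widetilde Y:=\Hom_U(E,Y)$$
a commutative algebra in $\Rep(U^c)$. By \cite{Lin}, \cite{CKM} the $\lambda$ occurring in $Y$ span a fusion subcategory, and the product of $Y$ makes $\lambda\mapsto Y_{\bar\lambda}$ a braid-reversing equivalence onto a subcategory of $\Rep(U^c)$. The algebra $\widetilde Y$ is the image of the part of $E$ lying in the first subcategory. Hence it is an extension of $U^c$, the {\it mirror extension}.

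Explicitly, expand the vertex operator of $Y$ as $\sum_\alpha{\cal Y}_\alpha\otimes{\cal Y}'_\alpha$ along a basis ${\cal Y}_\alpha$ of intertwining operators of $U$. The vertex operator of $\widetilde Y$ is the combination of the ${\cal Y}'_\alpha$ whose coefficients are the structure constants of the coproduct of $E$. These constants do not depend on $Y$. So $\widetilde{Y_1}=\Hom_U(E,Y_1)$ is closed under the vertex operators of $\widetilde Y$ whenever $U\subset Y_1\subset Y$, and we also call it the mirror extension for $U\subset Y_1$. For the same reason
\begin{equation}\label{functor}
\widetilde{Y\otimes Y'}=\widetilde Y\otimes Y',\qquad
\widetilde{Y^A}=(\widetilde Y)^A,\qquad
\widetilde{P^c}=\text{the coset of $P$ in $\widetilde Y$},
\end{equation}
where $Y'$ is strongly rational, $A$ fixes $U$ pointwise, and $P\subset U^c$.

\subsection{Extensions of holomorphic orbifolds}\label{flux}
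Let $X$ be holomorphic and $\Gamma\subset\Aut(X)$ finite. Then $\Rep(X^\Gamma)$ is the Drinfeld center of $\mathrm{Vec}_\Gamma^\alpha$ for a class $\alpha\in H^3(\Gamma,\C^\times)$, which is compatible with restriction and additive under diagonal actions on tensor products (cf. \cite{DNR}, \cite{EG2}). Its objects are $\Gamma$-graded vector spaces with a compatible projective $\Gamma$-action. An irreducible object is supported on the conjugacy class of $g$ when it occurs in the $g$-twisted $X$-module. The untwisted objects form $\Rep(\Gamma)$.

Let $U$ be an extension of $X^\Gamma$ and $Q=\bigoplus_gQ_g$ the corresponding algebra. By the classification in \cite{DS}, $\Gamma$ is transitive on the primitive idempotents of $Q_1$, and these are central. Fix one of them, $p$, and let $H$ be its stabilizer. Then:
\begin{itemize}
\item the untwisted part of $U$ is $X^H$, and $pQ$ is $U$ regarded as an extension of $X^H$;
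\item $F=\{g: pQ_g\neq0\}$ is a normal subgroup of $H$, and for $g\in F$ the space $pQ_g$ is spanned by an invertible element of $pQ$.
\end{itemize}
By the first statement the pair $(H,F)$ does not change when $\Gamma$ is enlarged. If $\Pi$ is a normal subgroup of $\Gamma$, we say that $U$ is {\it $\Pi$-full} if $\Pi\subset F$. This does not depend on $p$.

\begin{lemma}\label{full}
Let $\Pi$ be perfect and let $U$ be $\Pi$-full.\par
(1) Every extension of $U$ is $\Pi$-full.\par
(2) If a finite group $A\subset\Aut(U)$ fixes $X^\Gamma$ pointwise, then $U^A$ is $\Pi$-full.\par
(3) If $X=X'\otimes X''$, $\Gamma=\Gamma'\times\Gamma''$ and $\Pi=\Pi'\times\Pi''$, then the coset of $X''^{\Gamma''}$ in $U$ is a $\Pi'$-full extension of $X'^{\Gamma'}$.
\end{lemma}
\begin{proof}
Ad (1): An invertible element of $pQ$ is not annihilated by any nonzero idempotent below $p$ in the larger algebra.

Ad (2): The stabilizer $A_0$ of $p$ acts on the lines $pQ_g$ by scalars which are multiplicative in $g\in F$. They are trivial for $g\in\Pi$, since $\Pi$ is perfect. So for $g\in\Pi$ and $0\neq x\in pQ_g$, the sum $\sum_{a\in A/A_0}a(x)$ is a nonzero element of $Q_g^A$. It is supported on $\sum_{a\in A/A_0}a(p)$, which is a primitive idempotent of $Q_1^A$.

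Ad (3): The group $\Gamma''$ acts by graded automorphisms on $\bigoplus_{g\in\Gamma'}Q_{(g,1)}$, and the coset corresponds to its fixed points. The proof of (2) applies with $A=\Gamma''$ and $g\in\Pi'$.
\end{proof}

\section{Mirror extensions and their standard realizations}
In this section $U=SU(N)_k\subset E$ is one of the conformal inclusions whose mirrors are constructed in \S4 of \cite{X1}. There are three series
\begin{align}
SU(N)_{N-2}&\subset SU(N(N-1)/2)_1, &&N\geq4,\nonumber\\
SU(N)_{N+2}&\subset SU(N(N+1)/2)_1, &&N\geq2,\label{series}\\
SU(N)_N&\subset Spin(N^2-1)_1, &&N\geq3,\nonumber
\end{align}
and four further cases
\begin{equation}\label{four}
\begin{gathered}
SU(2)_{10}\subset Spin(5)_1,\qquad SU(2)_{28}\subset(G_2)_1,\\
SU(3)_9\subset(E_6)_1,\qquad SU(3)_{21}\subset(E_7)_1.
\end{gathered}
\end{equation}
The ambient algebras used there are $SU(Nk)_1$ and $\bigotimes_iSU(N)_{k_i}$ with $\sum_ik_i=k$. They fit into the chain
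\begin{equation}\label{chain}
U\subset\bigotimes_iSU(N)_{k_i}\subset V_{A_{N-1}^k}\subset V_{A_{Nk-1}}=SU(Nk)_1.
\end{equation}
By level-rank duality (cf. \cite{ABI} and \S4.2 of \cite{X1}), $U$ is normal in $SU(Nk)_1$ with coset $SU(k)_N$.

\subsection{Changing the lattice}
\begin{lemma}\label{move}
Let $L\subset L'$ be positive definite even lattices, possibly of different rank, and let $U\subset V_L$.\par
(1) Assume that $U$ is normal in $V_{L'}$. Then it is normal in $V_L$. If one of the two cosets is strongly rational, so is the other, and in that case $\widetilde{V_L}$ is standard if and only if $\widetilde{V_{L'}}$ is.\par
(2) Let $N=2$ or $3$. If $U$ is normal in $V_L$ and the center of $SU(N)$ acts nontrivially on $V_{L'}$, then $U$ is normal in $V_{L'}$.
\end{lemma}
\begin{proof}
We have $V_L\otimes V_{L^\perp}=V_{L'}^A$, where $A$ is the dual of the finite group $L'/(L\oplus L^\perp)$.

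Ad (1): Normality passes to intermediate algebras by the formula for $U^{cc}$ in \S\ref{unitary}. The two cosets are related in the same way as $V_L$ and $V_{L'}$, so Th. \ref{known} gives the second assertion. By (\ref{functor}) we have $\widetilde{V_L}\otimes V_{L^\perp}=(\widetilde{V_{L'}})^A$, and $\widetilde{V_L}$ is the coset of $V_{L^\perp}$ in this algebra. This gives the third.

Ad (2): The double coset $U^{cc}\subset V_{L'}$ satisfies $(U^{cc})^A=U$, so it is a sum of simple currents. Since $V_{L'}$ is a $U^{cc}$-module, these have trivial monodromy with every $U$-module in $V_{L'}$. A nontrivial simple current has nontrivial monodromy with each module on which the center acts nontrivially. Hence $U^{cc}=U$.
\end{proof}

The next lemma allows us to lower the rank of the lattice. It is classical, and we include a proof. A simply laced Dynkin symbol will denote both the compact Lie algebra and its root lattice.

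\begin{lemma}\label{levi}
(1) The diagonal $su(2)$ of $A_1^4\subset D_4$ is conjugate to $so(3)\subset A_2\subset D_4$.\par
(2) The diagonal $su(3)$ of $A_2^3\subset E_6$, with glue vector $(1,1,1)$, is conjugate into $D_4\subset E_6$.
\end{lemma}
\begin{proof}
Ad (1): In both cases the vector representation of $so(8)$ restricts to $3+3+1+1$. So the two subalgebras are conjugate in $O(8)$, and hence in $SO(8)$ because there is a trivial summand.

Ad (2): The complexified adjoint representation of $E_6$ is the sum of $sl_3^3$, of $3\otimes3\otimes3$ and of its dual. So the centralizer $\mathfrak t$ of the diagonal $su(3)$ has dimension two, and is abelian. The centralizer of $\mathfrak t$ is a Levi subalgebra with center $\mathfrak t$. Its semisimple part has rank four and contains $su(3)$ with Dynkin index three. In a sum of algebras of type $A$ of total rank four the index is at most two. So the semisimple part is $D_4$.
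\end{proof}

\begin{lemma}\label{complete}
Let $Y$ be holomorphic and let $U\subset Y$ be normal with strongly rational coset. Then $\Rep(\widetilde Y)$ is braid-reversed equivalent to $\Rep(E)$, and $\widetilde Y$ is the coset of $E$ in a holomorphic VOA with the same central charge as $Y$.
\end{lemma}
\begin{proof}
Since $Y$ is holomorphic, the equivalence of \S\ref{mirror} is between all of $\Rep(U)$ and all of $\Rep(U^c)$. It takes $E$ to $\widetilde Y$. Pass to local modules and apply (3) of Th. \ref{known}.
\end{proof}

\subsection{The three series}
\begin{proposition}\label{pseries}
For the inclusions (\ref{series}), $M=\widetilde{SU(Nk)_1}$ is standard.
\end{proposition}
\begin{proof}
In the order of (\ref{series}), the complement of $su(N)$ in the weight one space of $E$ has highest weights
$$\epsilon_1+\epsilon_2-\epsilon_{N-1}-\epsilon_N;\qquad 2\epsilon_1-2\epsilon_N;\qquad 2\epsilon_1-\epsilon_{N-1}-\epsilon_N\ \text{and its conjugate}.$$
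Level-rank duality transposes the positive and the negative part of these weights \cite{ABI}. This gives the corresponding weights for the inclusion of $SU(k)_N$ in (\ref{series}) (also cf. \cite{X1}). Let $c$ be the central charge of $SU(k)_N$. It follows that $M_1\neq su(k)$, and that $\dim M_1\geq c(c+2)$ in the first two cases and $\dim M_1\geq c(2c-1)\geq c(c+2)$ in the third.

The Lie algebra $M_1$ is reductive. Since $SU(k)_N$ contains the conformal vector, $su(k)$ projects nontrivially to every nonzero ideal. If $M_1$ were not simple, $M$ would contain $SU(k)_a\otimes SU(k)_b$ with $a,b>0$ and $a+b=N$, whose central charge exceeds $c$. So $M_1$ is simple, and being the target of a proper conformal inclusion it has level one \cite{SW}. It is not $C_l$ with $l\geq2$, for then $c>l$ and $\dim M_1=c(l+2)<c(c+2)$. For all other types the level one modules of integer conformal weight are simple currents. So $M$ is a simple current extension of an affine VOA.
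\end{proof}

\subsection{The four exceptional cases}
\begin{proposition}\label{pfour}
For the inclusions (\ref{four}), $\widetilde{SU(Nk)_1}$ is standard.
\end{proposition}
\begin{proof}
By Lemma \ref{move} we may start from the lattice $A_{N-1}^k$. We first embed a few of its summands in $E_8$ so that the center of $SU(N)$ acts nontrivially on $V_{E_8}$. This happens when the sum of the first fundamental weights of these summands is not in $E_8$.
\begin{itemize}
\item For $N=2$ we map $A_1^4$ onto the span of four pairwise orthogonal simple roots. Half of their sum is not in $E_8$.
\item For $N=3$ we map $A_2^3$ onto three summands of $A_2^4\subset E_8$. Changing the sign of one of the three embeddings changes the sum by twice a fundamental weight of $A_2$, which is not in $E_8$. So one of the two signs works.
\end{itemize}
We keep this copy of $E_8$ as a direct summand from now on, and change the remaining summands as follows:
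$$
\begin{array}{ll}
SU(2)_{10}:&A_1^6\subset E_8,\\
SU(2)_{28}:&A_1^{24}\subset D_4^6\supset A_2^6\subset E_6^2\supset D_4^2\subset E_8,\\
SU(3)_{9}:&A_2^6\subset E_6^2\supset D_4^2\subset E_8,\\
SU(3)_{21}:&A_2^{18}\subset E_6^6\supset D_4^6\subset E_8^3.
\end{array}
$$
At each sign $\supset$ we use Lemma \ref{levi} to conjugate $U$ into the smaller lattice VOA by an inner automorphism. In the second line, after the first such step $su(2)$ is embedded as $so(3)$ in each $A_2$, so it lies in the diagonal $su(3)$ of each triple and (2) of Lemma \ref{levi} applies. By Lemma \ref{move}, $U$ is normal with strongly rational coset at every stage, and it is enough to show that $\widetilde Y$ is standard for the last lattice VOA $Y$.

In the first three cases $Y=V_{E_8^2}$. By Lemma \ref{complete} and Th. \ref{small}, $\widetilde Y$ is the coset of $E$ in a lattice VOA, and so it is standard.

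In the last case $Y=V_{E_8^4}$. Here $\widetilde Y$ has central charge $25$, and $\Rep(\widetilde Y)$ is the reverse of $\Rep((E_7)_1)$, which is $\Rep(SU(2)_1)$. The fourth summand of $A_2^4\subset E_8$ gives $SU(2)_1\subset SU(3)_1\subset U^c\subset\widetilde Y$. Let $M$ be the coset of this $SU(2)_1$ in $\widetilde Y$. It has $c=24$, and $M_1$ contains the $u(1)$ of $su(3)$ commuting with $su(2)$. Since $SU(2)_1$ has only two irreducible modules, $M\otimes SU(2)_1$ is the fixed point algebra of $-1\in SU(2)$ in $\widetilde Y$. By Th. \ref{known}, $M$ is strongly rational, its Witt class is trivial, and $\mu_M$ is $1$ or $4$. So $M$ has a holomorphic extension of index at most two, which is necessarily a simple current extension. That extension is standard by Th. \ref{small}. Hence so are $M$ and $\widetilde Y$.
\end{proof}

\subsection{The first main theorem}
\begin{theorem}\label{main1}
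(1) For every inclusion in (\ref{series}) and (\ref{four}), the mirror extensions associated with $SU(N)_k\subset SU(Nk)_1$ and with the diagonal inclusions $SU(N)_k\subset\bigotimes_iSU(N)_{k_i}$ are standard.\par
(2) Let $c=144/145$ and let
$$W=L(c,0)\oplus L(c,24)\oplus L(c,78)\oplus L(c,189)$$
be the exceptional VOA of type $(A_{28},E_8)$. There is an inclusion $SU(2)_{27}\otimes SU(2)_1\subset V_{E_8^2}$, with coset $P$, such that $W$ is the coset of $(G_2)_1\otimes P$ in a lattice VOA of rank $16$.
\end{theorem}
\begin{proof}
Ad (1): The first family is covered by Prop. \ref{pseries} and Prop. \ref{pfour}. By Lemma \ref{move} the mirror extension for $V_{A_{N-1}^k}$ is also standard. Let $P_j$ be the coset of the normal subalgebra $SU(N)_j\subset V_{A_{N-1}^j}$. In (\ref{chain}), $\bigotimes_iSU(N)_{k_i}$ is the coset of the standard algebra $\bigotimes_iP_{k_i}$ in $V_{A_{N-1}^k}$. Now use the last formula of (\ref{functor}).

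Ad (2): In the proof of Prop. \ref{pfour} four summands $A_1$ are never moved. So at the last stage $SU(2)_{28}$ is still the diagonal of a subalgebra $Y_1=SU(2)_{27}\otimes SU(2)_1$ of $Y=V_{E_8^2}$. The constituents of $(G_2)_1$ have spins $0,5,9,14$, so $\widetilde{Y_1}=W$ by the Goddard--Kent--Olive branching rules. We saw that $\widetilde Y$ is the coset of $(G_2)_1$ in a lattice VOA of rank $16$. The coset of $P$ in $\widetilde Y$ is an extension of $W$, and $W$ has no proper extension by the classification in \cite{KL}, \cite{DL}.
\end{proof}

\begin{remark}
Lattice VOAs are strongly local \cite{G}, and cosets of their subalgebras correspond to cosets of nets (cf. \S7 of \cite{CKLW}). So (2) holds verbatim for the conformal net of \cite{KL}.
\end{remark}

\section{Holomorphic algebras which are not standard}
Let $X=V^\natural$ be the moonshine VOA \cite{FLM}. It is holomorphic with $c=24$ and $X_1=0$, and it is generated by the indecomposable algebra $X_2$. Its automorphism group is the Monster $\M$, and $X_2^\M=\C\omega$. For a finite set $\Omega$ let $X^\Omega$ be the tensor product of copies of $X$ indexed by $\Omega$. An automorphism permutes the summands of the weight two algebra, so $\Aut(X^\Omega)=\M\wr\Sym(\Omega)$.

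We will find a family of algebras such that, if the result of one of the four constructions contains a member of the family, then so does one of its ingredients. A finite group can permute any number of commuting members, so we need estimates which are uniform in $\Omega$.

\subsection{Generators of symmetric powers}
\begin{proposition}\label{generators}
There is $K\geq4$ such that for every $\Omega$ the algebra $(X^\Omega)^{\M\wr\Sym(\Omega)}$ is generated by its elements of weight at most $K$.
\end{proposition}
\begin{proof}
Put $B=X^\M$. Then $B$ is $C_2$-cofinite, $B_1=0$ and $B_2=\C\omega$. For $v\in B$ let $s(v)=\sum_{i\in\Omega}v^{(i)}$. Applying $s(v)_{(-1)}$ to a symmetrized tensor with $l$ nontrivial factors gives one with $l+1$ factors, plus shorter ones. So the $s(v)$ generate $(B^\Omega)^{\Sym(\Omega)}$. Moreover $s(u)_{(j)}s(v)=s(u_{(j)}v)$ for $j\geq0$. It is therefore enough to show that for large $w$ the space $B_w$ is spanned by the products $u_{(j)}v$ with $j\geq0$ and $\wt u,\wt v<w$.

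Let $\varphi$ be a linear form on $B_w$ which vanishes on these products. In particular $\varphi(L_{-1}B_{w-1})=0$. We will use the identity
\begin{equation}\label{iterate}
(\omega_{(-k)}u)_{(j)}=\sum_{t\geq0}\binom{k+t-1}{t}\left(L_{-k-t-1}u_{(j+t)}-(-1)^ku_{(j-k-t)}L_{t-1}\right)
\end{equation}
for $k\geq1$. For $y\in B_h$ with $d=w-h\geq1$ put $f(y)=\varphi(L_{-d}y)$. Then $f(\1)=0$, and for $d\geq2$
\begin{equation}\label{derivative}
f(L_{-1}y)=(2-d)f(y).
\end{equation}
Suppose that $d\geq2$, $0\leq j\leq h-2$ and $k=d+j-2\geq1$. Then $\omega_{(-k)}\omega$ has weight less than $w$, and (\ref{iterate}) with $u=\omega$ gives
\begin{equation}\label{relation}
\sum_{i\geq-1}\left[\binom{d+i-2}{i+1-j}-(-1)^k\binom{d+i+j-2}{i+1}\right]f(L_iy)=0.
\end{equation}
Binomial coefficients with negative lower entry are zero.

{\it Step 1: $f(\omega)=0$ for large $w$.} If $w$ is odd, (\ref{relation}) with $y=\omega$ and $j=0$ reads $2(d-2)f(\omega)=0$.

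Let $w$ be even, and put $\gamma(y)=w^{-h}f(y)$ for $y\in B_h$. We write $\approx$ for a linear relation whose coefficients are given up to $O(1/w)$. For fixed $h$, (\ref{derivative}) says $\gamma(L_{-1}y)\approx-\gamma(y)$. For even $h$, relation (\ref{relation}) with $j=1$, and the difference of the relations with $j=3$ and $j=1$, give
\begin{equation}\label{limit}
\sum_{i\geq-1}\frac{\gamma(L_iy)}{(i+1)!}\approx0\quad(h\geq4),\qquad
\sum_{i\geq0}\frac{\gamma(L_iy)}{i!}\approx0\quad(h\geq6).
\end{equation}
Let $a=\gamma(\omega)$, $p=\gamma(L_{-2}\omega)$ and $q=\gamma(L_{-4}\omega)$. We have $\gamma(L_{-n}\1)\approx(-1)^na/(n-2)!$. Since $L_{-1}L_{-2}\omega=2L_{-3}\omega+L_{-5}\1$, we also have $\gamma(L_{-3}\omega)\approx a/12-p/2$. At $c=24$,
\begin{gather*}
L_1L_{-2}\omega=3L_{-3}\1,\qquad L_2L_{-2}\omega=32\omega,\\
L_1L_{-4}\omega=5L_{-3}\omega,\qquad L_2L_{-4}\omega=6L_{-2}\omega+12L_{-4}\1,\\
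L_3L_{-4}\omega=7L_{-3}\1,\qquad L_4L_{-4}\omega=136\omega,
\end{gather*}
and the higher $L_i$ give multiples of $\1$. Taking $y=L_{-2}\omega$ and $y=L_{-4}\omega$ in (\ref{limit}) we get
$$3p+\tfrac{23}{6}a\approx0,\qquad 5q-\tfrac14p+\tfrac{41}{20}a\approx0,\qquad 6q+\tfrac12p+\tfrac{95}{12}a\approx0.$$
Eliminating $p$ and $q$ from the limiting system leaves $\frac{3991}{180}a=0$. So the system is nonsingular for large $w$, and $a=0$.

{\it Step 2: $f=0$.} We use induction on $h$. The cases $h\leq2$ and $d=1$ are done. If $h\geq3$ and $d\geq2$, take $j=1$ in (\ref{relation}). The terms with $i\geq1$ vanish by induction. By (\ref{derivative}) the remaining coefficient of $f(y)$ is $(h-1)d+2$ for even $d$ and $(d-2)(1-h)$ for odd $d$. Both are nonzero.

{\it Step 3: $\varphi(u_{(-k-1)}v)=0$ for $k\geq1$.} We use induction on $\wt v$. If $v=\1$ the product lies in $L_{-1}B$. Otherwise $\wt v\geq2$, so $\omega_{(-k)}u$ has weight less than $w$. Apply (\ref{iterate}) with $j=0$ to $v$ and evaluate $\varphi$. The terms beginning with $L_{-k-t-1}$ vanish by Step 2, and the other terms with $t\geq2$ vanish by induction. Since $u_{(-k)}L_{-1}v\equiv-k\,u_{(-k-1)}v$ modulo $L_{-1}B$, what remains is $k(\wt v-1)\varphi(u_{(-k-1)}v)=0$.

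Thus $\varphi$ vanishes on $C_2(B)\cap B_w$, which is all of $B_w$ for large $w$.
\end{proof}

\subsection{The groups}
For $h\in\M$ let $\rho(h)$ be the conformal weight of the $h$-twisted $X$-module. It is positive for $h\neq1$ by Th. \ref{known}. Let $\delta>0$ be the minimum of $3/4$ and these positive numbers. Fix $r\geq5$ with $\delta r>K$, and put $m=|\M\wr A_r|$. From now on $A_r$ and $S_r$ denote alternating and symmetric groups.

Let $\Omega_n=\{1,\dots,n\}\times\{1,\dots,r\}\times\{1,\dots,m\}$. We regard it as $n$ {\it blocks}, each a rectangle with $r$ {\it rows} and $m$ {\it columns}. Put
$$\Gamma=(\M\wr S_r)\times S_m,\qquad \Pi=(\M\wr A_r)\times A_m.$$
These groups act on $X^{\Omega_1}$: each copy of $\M$ acts diagonally on one row, $S_r$ permutes the rows, and $S_m$ permutes the columns. Then $\Gamma_n=\Gamma\wr S_n$ acts on $X^{\Omega_n}$, and $\Pi^n$ is a perfect normal subgroup of it. Let $R_n=(X^{\Omega_n})^{\Gamma_n}$.

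\begin{lemma}\label{groups}
(1) For $1\neq g\in\Gamma_n$ the $g$-twisted $X^{\Omega_n}$-module has conformal weight greater than $K$.\par
(2) An automorphism of $X^{\Omega_n}$ which fixes $(R_n)_4$ pointwise lies in $\Gamma_n$.\par
(3) If $\Pi^n\subset H\subset\Gamma_n$, the normalizer of $H$ in $\Aut(X^{\Omega_n})$ lies in $\Gamma_n$.
\end{lemma}
\begin{proof}
Ad (1): The graded trace of $g$ is $\prod T_h(l\tau)$. Here the product is over the cycles of $g$, $l$ is the length of a cycle, $h\in\M$ is its cycle product, and $T_h$ is the graded trace of $h$ on $X$. By \cite{DLM} the character of a twisted module is a nonzero multiple of the graded trace at $-1/\tau$. Hence the conformal weight is
$$\sum\left(l-\frac1l+\frac{\rho(h)}{l}\right).$$
Each cycle with $l>1$ or $h\neq1$ contributes at least $\delta l$. For $g\neq1$ these cycles cover a whole row or a whole column. So the sum is at least $\delta r>K$.

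Ad (2): Let $u_s$ be an orthonormal basis of $X_2$ for the invariant bilinear form. Then $(R_n)_4$ contains
$$\sum_{i\neq j\ \text{in one column}}\omega^{(i)}_{(-1)}\omega^{(j)}\qquad\text{and}\qquad
\sum_{i\neq j\ \text{in one row}}\ \sum_s(u_s^{(i)})_{(-1)}u_s^{(j)}.$$
An automorphism $t$ fixing both permutes the columns and the rows, so its permutation lies in $(S_r\times S_m)\wr S_n$. After multiplying by an element of $\Gamma_n$ we may assume $t=(t_i)\in\M^{\Omega_n}$. The second vector then shows that $t_i=t_j$ for $i,j$ in one row.

Ad (3): Let $t$ normalize $H$. It normalizes $H\cap\M^{\Omega_n}=\M^{nr}$, whose simple factors are supported on the rows. So $t$ permutes the rows. Let $\bar H$ be the image of $H$ in $\Sym(\Omega_n)$, and let $D\subset S_m^n$ be the kernel of its action on the set of rows. The group $\bar H/D$ lies between $A_r^n$ and $S_r\wr S_n$, so its $3$-cycles generate $A_r^n$. Therefore $t$ normalizes both $D$ and $A_r^n\times D$. The centralizer of $D$ in $A_r^n\times D$ has commutator subgroup $A_r^n$, whose orbits are the columns. So $t$ permutes the columns too, and as in (2) we may assume $t\in\M^{\Omega_n}$. Now $t$ normalizes the diagonal $\M$ in each row. Since $\M$ has trivial center, $t$ is constant on each row.
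\end{proof}

\begin{definition}
A VOA is admissible of size $n\geq1$ if it is isomorphic to a $\Pi^n$-full extension of $R_n$.
\end{definition}

\begin{lemma}\label{exists}
There is a holomorphic admissible VOA $V$ of size one.
\end{lemma}
\begin{proof}
Let $\alpha\in H^3(\Pi,\C^\times)$ be the class of the action on $X^{\Omega_1}$. The group $\M\wr A_r$ acts diagonally on $m$ columns, so on this group $\alpha$ is divisible by its order $m$, and vanishes. The group $A_m$ permutes copies of a holomorphic VOA whose central charge is divisible by $24$, and the class of such an action vanishes by \cite{EG2}. Both groups are perfect, so $\alpha=0$ by the K\"unneth formula. Hence the group algebra $\C[\Pi]$ is a Lagrangian algebra in $\Rep((X^{\Omega_1})^\Pi)$. The corresponding extension $V$ is holomorphic and has $H=F=\Pi$.
\end{proof}

\subsection{Rigidity of admissible algebras}
In the next proof we lift an automorphism to an extension by following its action on modules. This method is used in \cite{Sh} for $V_L^+$; also cf. \cite{AM} for $X^\M$.

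\begin{proposition}\label{rigid}
If $U$ is admissible of size $n$, every automorphism $a$ of $U$ fixes $R_n$ pointwise.
\end{proposition}
\begin{proof}
The untwisted part of $U$ is $(X^{\Omega_n})^H$ with $\Pi^n\subset H\subset\Gamma_n$. By (1) of Lemma \ref{groups} it contains all vectors of $U$ of weight at most $K$. Let $Z$ be the algebra generated by these vectors. Then $a(Z)=Z$. By Prop. \ref{generators}, $Z$ contains $(X^{\Omega_n})^{\M\wr\Sym(\Omega_n)}$. The Galois correspondence \cite{HMT} gives $Z=(X^{\Omega_n})^{H'}$, where $H'\supset H$ is the pointwise stabilizer of $Z$. By (2) of Lemma \ref{groups}, $H'\subset\Gamma_n$. In particular $R_n\subset Z$.

By (1) of Lemma \ref{groups} the irreducible $Z$-modules of conformal weight at most two are untwisted. They correspond to the constituents of the faithful representation of $H'$ on $(X^{\Omega_n})_2$, so they generate $\Rep(H')$ under fusion. Twisting by $a$ preserves conformal weights and fusion rules, and hence preserves the set of untwisted modules.

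It follows that $X^{\Omega_n}$, regarded as an extension of $Z$ through $a$, is equal to its untwisted part. By \S\ref{flux} it is isomorphic over $Z$ to the fixed point algebra of a subgroup of $H'$. Comparing graded dimensions shows that this subgroup is trivial. In other words, $a|_Z$ extends to an automorphism $t$ of $X^{\Omega_n}$. Since $t(Z)=Z$, it normalizes $H'$. By (3) of Lemma \ref{groups} we get $t\in\Gamma_n$, so $t$ fixes $R_n$.
\end{proof}

\begin{lemma}\label{central}
If $Y$ has an admissible subalgebra, then it has a normal admissible subalgebra $U$, with conformal vector $e$, such that
$$Y_1\subset U^c,\qquad Y_2=\C e\oplus(U^c)_2.$$
Every $x\in Y_2$ with $x_{(1)}x=2x$ lies in $U^c$ or in $e+U^c$.
\end{lemma}
\begin{proof}
Choose $U$ of minimal size $n$. By (1) of Lemma \ref{full} we may replace it by $U^{cc}$. As an $R_n$-module $Y$ is a sum of irreducibles, so by (1) of Lemma \ref{groups} the eigenvalues of $L_0^e$ lie in $\{0\}\cup[2,\infty)$. Since $L_0^e\leq L_0$, the formulas of \S\ref{unitary} give $Y_1\subset U^c$ and $Y_2=U_2\oplus(U^c)_2$.

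We have $U_2=(X^{\Omega_n})_2^H$ with $H\supset\Pi^n$, and $\Pi$ is transitive on a block. So $U_2$ has a basis of commuting Virasoro vectors $e_J$, one for each orbit $J$ of $H$ on the set of blocks. The PCT operator permutes the $e_J$. It fixes each of them, because they are orthogonal for the invariant bilinear form and the scalar product is positive. Hence the coset of $e-e_J$ in $U$ is a unitary subalgebra. It is admissible of size $|J|$ by (3) of Lemma \ref{full}. By minimality there is only one orbit, and $U_2=\C e$.

Finally, if $x=\lambda e+x'$ with $x'\in U^c$, then $x_{(1)}x=2x$ implies $\lambda^2=\lambda$.
\end{proof}

\begin{proposition}\label{descent}
Assume that $Y$ has an admissible subalgebra.\par
(1) $Y$ has central charge at least $24rm$, and it is neither a lattice nor an affine VOA.\par
(2) If $Y=Y'\otimes Y''$, then $Y'$ or $Y''$ has an admissible subalgebra.\par
(3) If $A\subset\Aut(Y)$ is finite, then $Y^A$ has an admissible subalgebra.
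\end{proposition}
\begin{proof}
Take $U$ and $e$ as in Lemma \ref{central}, and let $n$ be the size of $U$.

Ad (1): The central charge of $U$ is $24nrm$. In a lattice or affine VOA the conformal vector is generated by $Y_1$. It would then lie in $U^c$, which is impossible.

Ad (2): The conformal vectors of $Y'$ and $Y''$ have sum in $e+U^c$. By Lemma \ref{central} one of them, say that of $Y''$, lies in $U^c$. Then $U\subset Y'$.

Ad (3): Let $a\in A$. If $a(e)\in e+U^c$, then $a(e)=e$, since $a$ is unitary and $e$ is orthogonal to $U^c$. In this case $a(U)=U$ by normality. Otherwise $a(e)\in U^c$, and $a(U)$ commutes with $U$. So the distinct conjugates of $U$ commute with each other, and generate a subalgebra $U^{\otimes l}$ on which $A$ acts through $\Aut(U)\wr S_l$. This is a $\Pi^{nl}$-full extension of $R_{nl}$. By Prop. \ref{rigid}, $A$ fixes $(R_n^{\otimes l})^{S_l}\supset R_{nl}$ pointwise. By (2) of Lemma \ref{full}, $(U^{\otimes l})^A\subset Y^A$ is admissible.
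\end{proof}

\subsection{The second main theorem}
For $C>0$ let ${\cal S}_C$ be the smallest class closed under isomorphism which contains all lattice and affine VOAs and all VOAs of central charge at most $C$, and which is closed under tensor products, under passing to any subalgebra, and under passing from $Y^A$ to $Y$ for any finite group $A$. It contains every standard VOA.

\begin{theorem}\label{main2}
For every $C$ there is a unitary, strongly rational, holomorphic VOA which does not belong to ${\cal S}_C$. In particular there are infinitely many such VOAs which are not standard, and which are not even subalgebras of a standard VOA.
\end{theorem}
\begin{proof}
Choose $r$ so large that $24rm>C$. By Prop. \ref{descent} the class of VOAs without admissible subalgebras contains the generators of ${\cal S}_C$, and is closed under tensor products and under passing from $Y^A$ to $Y$. It is clearly closed under passing to subalgebras. So it contains ${\cal S}_C$. It does not contain the VOA $V$ of Lemma \ref{exists}.
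\end{proof}

\subsection{Two questions}
The conformal inclusion $SU(8)_{10}\subset Spin(70)_1$ is not among those used in \cite{X1}, and we have not found a chain of lattices for it as in Prop. \ref{pfour}.
\begin{question}
Is the corresponding mirror extension of $SU(10)_8$ standard?
\end{question}
Our proof of Th. \ref{main2} controls fixed point subalgebras, but not general subalgebras of finite index. This leaves open the following.
\begin{question}
Does Th. \ref{main2} remain true if one may also adjoin twisted sectors of arbitrary finite groups?
\end{question}

\end{document}
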